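\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\title{Heights of projected Gross--Schoen cycles\\ and the slope of fibred surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the slope of a fibred surface of genus $g$ from below by an increasing
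function of the rank $u$ of the unitary summand of its Hodge bundle, for every
value that $u$ can take. For $u\le g/2$ the bound is $4(g-1)/(g-u)$, which is
optimal; for $u>g/2$ it exceeds $8-8/g$. The same bound holds when
$u\le(5g+1)/6$ is the dimension of an abelian subvariety of the generic Jacobian
with good reduction everywhere.
\end{abstract}

{\scriptsize {\it Key words.} Fibration, slope, relative irregularity, unitary
rank, Gross--Schoen cycle.}

\section{Introduction and preliminaries}

Throughout, $f\colon S\to B$ is a relatively minimal fibration of genus $g\ge2$
from a smooth complex projective surface to a smooth curve. Its relative
invariants
\[
K_f^2=(K_S-f^*K_B)^2,\quad \chi_f=\deg f_*\omega_f,\quad
e_f=12\chi_f-K_f^2,\quad q_f=q(S)-g(B)
\]
are non-negative. If $f$ is not locally trivial then $\chi_f>0$, and the
\emph{slope} $s(f)=K_f^2/\chi_f\le12$ is defined. The slope inequality of Xiao
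and Cornalba--Harris (\cite{X}, \cite{CH}) says that $s(f)\ge4(g-1)/g$.

The Hodge bundle splits as $f_*\omega_f=\mathcal A\oplus\mathcal U$, with
$\mathcal A$ ample and $\mathcal U$ unitary flat (see \cite{CD}). The rank $u_f$
of $\mathcal U$ is the \emph{unitary rank} of $f$. Xiao's inequality
$K_f^2\ge(2g-2)\mu_{\max}(f_*\omega_f)$ gives
\begin{equation}\label{xiao}
s(f)\ge\frac{2(g-1)}{g-u_f},\qquad\text{hence}\qquad q_f\le u_f\le\frac{5g+1}6 .
\end{equation}

We are interested in how the slope grows with $q_f$ and $u_f$. Barja and Stoppino
\cite{BS} proved that
\[
s(f)\ge\frac{4(g-1)}{g-[m/2]},\qquad m=\min\{\Cliff(f),q_f\},
\]
and conjectured that $s(f)\ge4(g-1)/(g-q_f)$ whenever $q_f<g-1$. An analogous
bound for double cover fibrations is in \cite{CS}. Lu and Zuo proved the
conjecture for hyperelliptic fibrations \cite{LZ1} and for $q_f\le g/9$
\cite{LZ2}. In \cite{LZ2} they also showed that $s(f)>4(g-1)/(g-q_f/2)$ if
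$q_f>0$, and that the conjecture fails for $q_f=(g+1)/2$. For the unitary rank,
Riva and Stoppino \cite{RS} obtained bounds involving the Clifford index, such as
$s(f)\ge(4g-4-2u_f)/(g-u_f)$ for $u_f\le\Cliff(f)$.

We show that a factor of the Jacobian raises the slope as soon as it does not
degenerate. It need not be constant, or even unitary. Let $J$ be the Jacobian of
the generic fibre, and let $\mathbb V=R^1f_*\Q$ over the regular values of $f$.

\begin{defi}
A \emph{good factor of rank $u$} is a Rosati-symmetric idempotent
$p\in\End(J)\otimes\R$ whose image in $\mathbb V_\R$ has rank $2u$ and trivial
local monodromy around every point of $B$.
\end{defi}

There are always good factors of ranks $q_f$ and $u_f$. Moreover, every
$u$-dimensional abelian subvariety of $J$ with good reduction everywhere gives
one of rank $u$ (Lemma \ref{good}). Our main result is

\begin{teo}\label{main}
Let $f$ be non locally trivial, with a good factor of rank $u$, where
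$1\le u\le(5g+1)/6$. Then
\[
s(f)\ge\frac{4(g-1)}{g-u^*},\qquad
u^*=\begin{cases}u&\text{if }u\le g/2,\\[1mm]
\dfrac{u(2u+1)}{4u-g+1}&\text{if }u\ge g/2.\end{cases}
\]
\end{teo}

Nothing is assumed on the general fibre or on the singular fibres. The number
$u^*$ increases with $u$, and by \eqref{xiao} the theorem applies to every
positive value of $q_f$ and of $u_f$. In particular we have

\begin{cor}
Let $f$ be non locally trivial.
\begin{itemize}
\item[(i)] If $u_f\le g/2$, then $s(f)\ge4(g-1)/(g-u_f)$.
\item[(ii)] If $u_f>g/2$, then $s(f)>8-8/g$. If moreover
$(2u_f-g)(2u_f-g-1)\ge g+1$, then $s(f)\ge8$.
\end{itemize}
The same statements hold with $q_f$ in place of $u_f$.
\end{cor}

Theorem \ref{main} is sharp for all $u\le g/2$, and for $(g,u)=(3,2)$ and $(4,3)$.
For $u=(g+1)/2$ it gives $8-8(g+1)/(g^2+3g-2)$, while there are examples of slope
$8-4/(g-1)$. We do not determine the optimal bound for $u>g/2$ and $g\ge5$.

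\medskip

Our starting point is Zhang's formula for the height of the Gross--Schoen cycle
\cite{Zh}. Zhang proposed to deduce the slope inequality for semistable
fibrations from the positivity of this height, and Cinkir \cite{Ci} proved the
required inequality on graphs. In section 2 we split the cycle by means of $p$,
as Gross and Kudla \cite{GK} did with Hecke projectors, and use the positivity of
three of the pieces. This proves the semistable case, with a surplus attached to
each node. Semistable reduction changes the slope, so the general case needs a
further argument. In section 3 we show that the surplus covers the change, by a
local analogue of Xiao's method. Section 4 contains the examples.

\section{Heights of projections of the Gross--Schoen cycle}

\begin{lem}\label{good}
An abelian subvariety of $J$ with good reduction everywhere defines a good factor
whose rank is its dimension. There are good factors of ranks $q_f$ and $u_f$.
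Every good factor factors through a quotient of $J$ which extends to an abelian
scheme over $B$.
\end{lem}
\begin{proof}
The first claim follows from Poincar\'e's reducibility theorem, and it applies to
the fixed part of $J$, which has dimension $q_f$. The local system $\mathbb V$ is
semisimple, and the centre of $\End(\mathbb V)$ lies in $\End(J)\otimes\Q$
(\cite[4.2.6, 4.2.8]{De}). So any conjugation-invariant sum of isotypic
components of $\mathbb V_\C$ is the image of a symmetric real idempotent.

The sum of the irreducible unitary subsystems with trivial local monodromy is of
this kind. It equals $\mathbb U\oplus\overline{\mathbb U}$, where
$\mathcal U=\mathbb U\otimes\mathcal O_B$ (see \cite{CD}). The sum of \emph{all}
irreducible subsystems with trivial local monodromy is also of this kind, and it
is defined over $\Q$. By the N\'eron--Ogg--Shafarevich criterion it gives the
required quotient.
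\end{proof}

From now on we fix $p$ and $u$ as in Theorem \ref{main}. We put $a=g-u$ and write
$u^*=(1-\theta)u$. Thus $\theta=0$ if $2u\le g$, and $\theta=(2u-g)/(4u-g+1)$
otherwise. In both cases $0\le\theta<1/3$ and $1\le u^*\le u$.

We regard a graph with edge lengths $L_e$ as an electric network. For a function
$\psi$ on the vertices and an edge $e$ oriented from $e^-$ to $e^+$, we put
\[
\nabla_e\psi=\frac{\psi(e^-)-\psi(e^+)}{L_e},\quad
\psi(e)=\frac{\psi(e^-)+\psi(e^+)}2,\quad
\langle\psi,\psi'\rangle=\sum_eL_e\nabla_e\psi\,\nabla_e\psi' ,
\]
and we call $\nabla_e\psi$ the \emph{flow} of $\psi$. A measure $\nu$ of mass zero
on the vertices determines a current $i_e(\nu)$, namely the flow of a function
whose net outflow is $\nu$. Thus $\int\psi\,d\nu=\sum L_ei_e(\nu)\nabla_e\psi$. The
effective resistance is $r(v,w)=\sum L_ei_e(\delta_v-\delta_w)^2$, and we extend
it bilinearly to measures.

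\medskip

In the rest of this section $f$ is semistable, with smooth fibre components. Let
$\Gamma$ be the metrized dual graph of a fibre. As vertices we may take any set
of components $C_v$ which contains those with $K_f\cdot C_v>0$ and leaves no
loops. Consider the $g$-dimensional Hermitian space
\[
\HH=\bigoplus_vH^0(\omega_{C_v})\oplus H_1(\Gamma,\C)\ \subset\
\bigoplus_vH^0(\omega_{C_v})\oplus\C^{\rm edges},
\]
with the Hodge norm on forms and the norm $\sum L_e|z_e|^2$ on edges. A function
$\phi$ acts diagonally on the larger space, by the numbers $\phi(v)$ and
$\phi(e)$. For a subspace $V$ with orthogonal projection $P_V$ we put
$\phi^V=P_V\phi P_V$. Norms of operators are Hilbert--Schmidt norms.

By Lemma \ref{good}, $p$ acts as the orthogonal projection onto a $u$-dimensional
subspace $U\subset\bigoplus H^0(\omega_{C_v})$. Let $W$ be its orthogonal
complement in $\HH$. Put $u_v=\tr1_v^U$ and define the probability measures
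\[
\mu=\frac1u\sum u_v\delta_v,\qquad k=\frac1{2g-2}\sum(K_f\cdot C_v)\delta_v .
\]
To an edge $e$ we attach the function $\phi_e(v)=i_e(\delta_v-\mu)$ and the numbers
\begin{gather*}
b_e=\|\phi_e^W\|^2-\phi_e(e)^2,\qquad X_e=\|P_W\phi_eP_U\|^2,\qquad
\iota_e=i_e(k-\mu),\\
\lambda_e=b_e+2\theta X_e+(g-1)(u^*-1)\iota_e^2 .
\end{gather*}
Finally let $\gamma(v)=\sum_eL_e\phi_e(v)^2$ and $M=\int\gamma\,d\mu$. Let $\ell$ be
the total length of $\Gamma$, and let
$\tau=\frac14\int_\Gamma(\partial_xr(x,v))^2dx$ be its tau constant, which does not
depend on $v$ (see \cite[\S3]{Ci}).

\begin{lem}\label{graph}
We have
\[
\frac12\sum_v(\val(v)-2)\gamma(v)+\frac32\tau-\frac\ell8
=\sum_eL_e\big(\|\phi_e^{H_1}\|^2-\phi_e(e)^2\big).
\]
\end{lem}
\begin{proof}
Put $c_e=\phi_e(e^-)-\phi_e(e^+)$, $\Phi=\sum L_e\phi_e(e)^2$, and
\[
G_e=\sum_{e'}L_{e'}\phi_{e'}(e)^2=\gamma(e)-\tfrac14L_ec_e .
\]
Let $(\beta_i)$ be an orthonormal basis of the real functions of $\mu$-mean zero,
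so that $\phi_e=\sum_i(\nabla_e\beta_i)\beta_i$. Put
$T_{ijl}=\sum_eL_e\beta_i(e)\nabla_e\beta_j\nabla_e\beta_l$. The orthogonal
complement of $H_1$ in $\C^{\rm edges}$ is spanned by the $\nabla\beta_i$, and the
projection onto it has diagonal entries $c_e$. Hence
\[
\sum L_e\|\phi_e^{H_1}\|^2=\sum(1-2c_e)G_e+\sum T_{ijl}^2 .
\]
The Leibniz rule gives $T_{ijl}+T_{jil}=\langle\beta_i\beta_j,\beta_l\rangle$.
Summing first over $l$, respectively over $i$, we obtain
\begin{align*}
\sum T_{ijl}(T_{ijl}+T_{jil})&=\sum c_eG_e+\Phi,\\
2\sum T_{ijl}T_{jil}=\sum T_{ijl}\langle\beta_j\beta_l,\beta_i\rangle
&=\Phi+\tfrac14\sum L_ec_e^2-M .
\end{align*}
Next, $\gamma/2$ has flow $\phi_e(e)$ along $e$, so its net outflow at $v$ is
$1-\mu(v)-\frac12\sum_{e\ni v}c_e$. Pairing with $\gamma$ gives
$2\Phi=\sum_v\gamma(v)-M-\sum_ec_e\gamma(e)$. Altogether
\[
\sum L_e\|\phi_e^{H_1}\|^2-\Phi=\tfrac12\sum(\val(v)-2)\gamma(v)
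+\tfrac32(\Phi+M)-\tfrac18\sum L_ec_e(2-c_e).
\]
On $e$ the function $\partial_xr(x,v)$ is linear, with slope $-2(1-c_e)/L_e$ and
mean value $\pm2(\phi_e(e)-\phi_e(v))$. Averaging its square over $v$ with respect
to $\mu$, we get $\tau=\Phi+M+\frac1{12}\sum L_e(1-c_e)^2$, and the lemma follows.
\end{proof}

Let $X$ be the generic fibre, $\xi=K_X/(2g-2)$, and $\Delta_\xi$ the Gross--Schoen
cycle on $X^3$. Each $t\in\End(J)\otimes\R$ corresponds to a real divisor class on
$X\times X$, trivial along $\xi$ in each variable. Let $h_t$ be its admissible
adelic extension, obtained from the canonical metric of the Poincar\'e bundle. For
the identity,
\[
h=h_1=\Delta+G_{\rm ad}-\hat\xi_1-\hat\xi_2 .
\]
Here $\Delta$ is the diagonal, $G_{\rm ad}$ is the admissible Green function,
$\hat\xi$ is the admissible extension of $\xi$ with $\hat\xi^2=0$, and the
subscripts on $\hat\xi$ denote pull-backs from the two factors.

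\begin{teo}[Zhang]\label{zhang}
The product $h_{t_1}h_{t_2}h_{t_3}$ equals the height pairing
$\langle\Delta_\xi,(t_1\otimes t_2\otimes t_3)\Delta_\xi\rangle$. It is
non-negative if the $t_i$ are symmetric idempotents. Moreover, summing over the
singular fibres,
\[
h^3=\frac{2g+1}{2g-2}K_f^2-\sum\Big(9\tau-\frac\ell4+3(g-1)\,r(k,k)\Big).
\]
\end{teo}

The first statement is \cite[Theorem 2.3.5]{Zh}, extended by linearity. For
symmetric idempotents the pairing is the height of the primitive cycle
$(t_1\otimes t_2\otimes t_3)\Delta_\xi$, which is non-negative by the Hodge index
theorem (\cite[\S1.4, \S2.4]{Zh}). The last statement is the formula
$h^3=\frac{2g+1}{2g-2}(K_f^2-\sum\epsilon)-\sum\varphi$ of
\cite[Theorem 1.3.1]{Zh}, combined with the expressions (\cite[\S4]{Ci})
\[
g\epsilon=4(g-1)\tau+2(g-1)^2r(k,k),\qquad
g\varphi=(5g-2)\tau+(g-1)^2r(k,k)-g\ell/4 .
\]

\begin{prop}\label{semistable}
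Summing over the edges of all singular fibres,
\[
\frac{g-u^*}{4(g-1)}K_f^2-\chi_f\ \ge\ \sum_eL_e\lambda_e .
\]
\end{prop}
\begin{proof}
All local terms are understood to be summed over the singular fibres. Put
$\mathsf X=\sum L_eX_e$, $\mathsf I=\sum L_e\iota_e^2$ and
$H_i=h_{1-p}^{\,i}h_p^{3-i}\ge0$, so that $h^3=H_0+3H_1+3H_2+H_3$. We have
$\ell=12\chi_f-K_f^2$, $r(k,k)=2\int\gamma\,dk-2\mathsf I$, and
$\|\phi_e^\HH\|^2=\|\phi_e^W\|^2+X_e+u\int\phi_e^2d\mu$. So Theorem \ref{zhang} and
Lemma \ref{graph} give
\begin{equation}\label{e1}
\frac{h^3}6=\frac g{4(g-1)}K_f^2-\chi_f-\sum L_eb_e-\mathsf X-uM+(g-1)\mathsf I .
\end{equation}

The map $x\mapsto(2g-2)x-K_X$ induces a morphism from $S$ to the abelian scheme of
Lemma \ref{good}. Hence $h_p$ is a real divisor class on $S\times_BS$, and
$y=-\frac12h_p|_\Delta$ is a nef class on $S$, of degree $u_v$ on $C_v$.

On $C_v\times C_w$ the class $h_p$ has degree zero on both rulings and square
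$-2u_{vw}$, where $u_{vw}=\tr(1_v^U1_w^U)$. It is numerically trivial on the
vertical divisors created by base change and by blowing up nodes. Therefore its
product with two vertical divisors vanishes. For a divisor $D$ on a model of $X$
we have $h_pD_1^2=h_pD_1\hat\xi_2=0$, and also $h_p^2D_1=-2yD$ because $p^2=p$.
Expanding $h$, we find
\begin{align*}
h_p^2h&=4y^2+4y\hat\xi-2\sum u_{vw}G_{\rm ad}(v,w),\\
h_ph^2&=2yK_f+8y\hat\xi-4\sum u_vG_{\rm ad}(v,v).
\end{align*}
The class $y-u\xi$ has degree zero on $X$. Let $-\mathsf n\le0$ be the square of its
extension of curvature zero, so that $\mathsf n$ is a N\'eron--Tate height. Then
\[
(y-u\hat\xi)^2=-\mathsf n-\sum u_vu_wG_{\rm ad}(v,w),\qquad
\Big(y-\frac{u}{2g-2}K_f\Big)^2=-\mathsf n-u^2\mathsf I .
\]
Now use $r(v,w)=G_{\rm ad}(v,v)+G_{\rm ad}(w,w)-2G_{\rm ad}(v,w)$, together with
$\sum_wu_{vw}=u_v$, $\sum u_{vw}r(v,w)=2\mathsf X$ and $r(\mu,\mu)=2M$. This gives
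\begin{align*}
H_0+H_1&=h_p^2h=4y^2+\tfrac2u(y^2+\mathsf n)-2uM+2\mathsf X,\\
H_2-H_0&=h_ph^2-2h_p^2h=2yK_f-8y^2-4\mathsf X,\\
yK_f&=\tfrac{g-1}u(y^2+\mathsf n)+(g-1)u\,\mathsf I+\tfrac u{4(g-1)}K_f^2 .
\end{align*}
Subtracting $\frac12(H_0+H_1)+\frac{1-\theta}2(H_2-H_0)$ from \eqref{e1}, we obtain
\begin{multline*}
\frac{g-u^*}{4(g-1)}K_f^2-\chi_f-\sum L_e\lambda_e
=\frac{H_3+3\theta H_2+(1-3\theta)H_0}6\\
+\frac{g-\theta(g-1)}u\,\mathsf n+\frac{g-2u+\theta(4u-g+1)}u\,y^2 .
\end{multline*}
By the choice of $\theta$, every term on the right is non-negative.
\end{proof}

It remains to study the numbers $\lambda_e$. A \emph{bridge} is an edge that
disconnects the graph.

\begin{lem}\label{edge}
{\rm(i)} If $e$ is not a bridge, then
$b_e\ge\sum\langle\phi_e\zeta,\zeta\rangle^2$ for any orthonormal system of
vectors $\zeta\in W$ with vanishing $e$-coordinate.

{\rm(ii)} We have $\lambda_e\ge0$ for every edge $e$.
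\end{lem}
\begin{proof}
(i) Let $z\ne0$ be the projection to $H_1$ of the basis vector of $e$. It lies in
$W$ and is orthogonal to the $\zeta$. On the edges other than $e$ it is a constant
multiple of $\nabla\phi_e$. Put $\phi=\phi_e-\phi_e(e)$. Then
$\langle\phi z,z\rangle$ is a multiple of the scalar product of the cycle $z$ with
$\nabla(\phi^2)$, so it vanishes. Thus $\phi_e(e)$ and the
$\langle\phi_e\zeta,\zeta\rangle$ are diagonal entries of $\phi_e^W$ in one
orthonormal basis.

(ii) By (i) we may assume that $e$ is a bridge. Let $A$ be one of its sides, of
arithmetic genus $n$, so that $1\le n\le g-1$. Put $x=\mu(A)$, $z=ux$ and
$\eta=\frac12-x$. Then
\[
\phi_e=1_A-x,\qquad\phi_e(e)=\eta,\qquad(g-1)\iota_e=n-gx-\eta .
\]
On $\HH$ the operator $1_A$ is a projection of rank $n$. So $1_A^W$ has rank at most
$n$ and trace $n-z$.

Suppose that $2u\le g$, and choose $A$ with $\eta\ge0$. Write
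$z/n=\frac12+\delta$. Then $\phi_e^W$ has an eigenvalue $\ge\eta-\delta$. If
$\delta\le0$, this gives $b_e\ge0$. If $\delta>0$, it gives $b_e\ge-2\eta\delta$. In
this case $u\ge2z>1$ and $gx-n\ge g\delta/u$, so
\[
(g-1)(u-1)\iota_e^2\ge\frac{u-1}{g-1}\cdot\frac{4g\delta\eta}u\ge2\eta\delta .
\]

Suppose that $2u>g$, and choose $A$ with $n\le g/2$. We have
\[
\|\phi_e^W\|^2+X_e=(n-z)(1-x)^2+(a-n+z)x^2,\qquad
X_e=n-z-\|1_A^W\|^2\le\frac{z(n-z)}n .
\]
Substituting, and writing $D=4u-g+1$, we get
\[
\lambda_e\ge\frac{2n+1}D\Big(\frac{g+1}nz^2-(2u+1)z\Big)
+\frac{u^*(2n-1)^2+4n(g-n)-g}{4(g-1)} .
\]
The minimum over $z\in\R$ is $P(n)/(4D(g^2-1))$, where
\begin{multline*}
P(n)=(g+1)\big[u(2u+1)(2n-1)^2+D(4n(g-n)-g)\big]\\-(g-1)(2u+1)^2n(2n+1).
\end{multline*}
This polynomial is concave, having leading coefficient $-2D(2a+1)$, and
\begin{align*}
P(1)&=(g-1)(g-2a)(6a+2-g)+(g+1)(2a+1)(a-1),\\
P(g/2)&=\tfrac12(g^2-1)(2a-1)(g-2a).
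\end{align*}
Both values are non-negative, because $a\ge1$ and $2a<g\le6a+1$.
\end{proof}

Proposition \ref{semistable} and Lemma \ref{edge} prove Theorem \ref{main} in the
setting of this section.

\section{Application to the slope of arbitrary fibrations}

Now $f$ is any relatively minimal fibration. We write $\{x\}$ for the fractional
part of $x$, and $x^+=\max(x,0)$.

\subsection*{Comparison with the semistable reduction}

Let $\wt S\to S$ be the minimal modification whose fibres have simple normal
crossings. Fix a singular fibre $\wt F=\sum m_vC_v$ and put $g_v=g(C_v)$. In its
dual graph, give the edge $e=vw$ the length $L_e=1/(m_vm_w)$, and put
$d_e=\gcd(m_v,m_w)$.

Delete the maximal chains of rational curves that end in a vertex of valence one.
We call the remaining graph $\Gamma_0$, and its edges \emph{links}. The other edges
at a vertex $v\in\Gamma_0$ are its \emph{tails}; by minimality they have
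$d_e\le m_v/2$. A \emph{chain vertex} is a rational one with two links and no tails.
When $v$ is fixed we write $m=m_v$, we measure flows away from $v$, and we let
$n_e$ be the multiplicity of the other end of $e$. Note that $m$ divides $\sum n_e$.

For $0\le t\le1$, let $\psi_t$ be the largest function on the vertices such that
$\psi_t(v)\le\min(t,1-1/m_v)$ and
\[
D_t=K_{\wt S/B}+\wt F_{\rm red}-\wt F+\sum m_v\psi_t(v)C_v
\]
is nef on $\wt F$. Thus $D_t$ is the positive part of a relative Zariski
decomposition. With $\sigma_e(t)=\nabla_e\psi_t$ we have
\begin{equation}\label{kappa}
\kappa_v(t):=m\,D_t\cdot C_v=m(2g_v-2)+\sum_{e\ni v}(m-\sigma_e(t))\ge0 .
\end{equation}
One checks from \eqref{kappa} that $\psi_0$ vanishes on $\Gamma_0$ and has flow $d_e$
along each deleted chain. The divisor $D_1$ is the pull-back of $K_f$, so
\emph{the flows at time $1$ are integers}.

At time $t$ we call $v$ \emph{rising} if $\psi_t(v)=t$, \emph{frozen} if
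$\psi_t(v)=1-1/m_v<t$, and \emph{free} otherwise. Free vertices have
$\kappa_v(t)=0$. Since $\psi_t$ is non-decreasing and $\psi_t-t$ is non-increasing,
a frozen vertex stays frozen, and $v\in\Gamma_0$ is rising on an interval $[0,t_v]$.
Let $\Gamma_t$ be the subgraph spanned by the rising vertices.

For a component $Y$ of $\Gamma_t$, let $\eta_Y$ be the function that equals $1$ on
$Y$, vanishes at the other non-free vertices, and is harmonic at the free ones. For
all but finitely many $t$ we have $\partial_t\psi_t=\sum_Y\eta_Y$. We say that $Y$
\emph{feeds} $e$ if $\nabla_e\eta_Y\ne0$.

For $v\in\Gamma_0$ and $j\in(0,1)\cap\frac1m\Z$ put
\[
\rho_v(j)=g_v-1+\sum_{e\ni v}\beta_e(j),\qquad
\beta_e(j)=\begin{cases}1/2&\text{if $e$ is a link and $jn_e\in\Z$},\\
\{-jn_e\}&\text{otherwise},\end{cases}
\]
and put $\rho_v(j)=0$ for other $j$. For a set of vertices $A$ we write
$\rho_A=\sum_{v\in A}\rho_v$, and similarly $\kappa_A$.

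Choose a cyclic cover $B'\to B$ of sufficiently divisible degree $N$, totally
ramified at all its branch points, and branched at least over the critical values
of $f$. The relatively minimal model $f'$ of the pull-back is semistable, and
\begin{equation}\label{bc}
K_f^2=\frac{K_{f'}^2}N+\sum_F\EE_F,\qquad\chi_f=\frac{\chi_{f'}}N+\sum_F\chi_F,
\end{equation}
where the local terms, which are Tan's invariants of the fibre \cite{Ta}, are
\[
\EE_F=2\int_0^1\kappa_{\Gamma_t}(t)\,dt,\qquad\chi_F=\sum_jj\,\rho_{\Gamma_0}(j).
\]
Indeed, $K_{\wt S/B}+\wt F_{\rm red}-\wt F$ pulls back to the relative canonical
class of the normalized base change. So $D_0$ pulls back to $K_{f'}$, and the first
formula follows by differentiating $D_t^2$.

For the second, the eigensheaf decomposition of a cyclic cover (\cite[\S3]{EV}) and
Riemann--Roch give
\[
\chi_F=\int_0^1\big[\chi(\omega_{\wt S})-\chi(\omega_{\wt S}(-\lfloor c\wt F\rfloor))\big]\,dc .
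\]
At $c=1-j$ the integrand jumps by $\chi(\omega_E)+\{c\wt F\}\cdot E$, where $E$ is
the sum of the $C_v$ with $cm_v\in\Z$. This number is $\rho_{\Gamma_0}(j)$: a deleted
chain contained in $E$, together with the node attaching it, contributes zero.

\medskip

Let $\Gamma'$ be the graph of the fibre of $f'$, with lengths divided by $N$, and
with the components lying over $\Gamma_0$ as vertices. Over a link $e$ it has $d_e$
edges, each of length $d_eL_e$. We apply section 2 to $\Gamma'$, and we keep the
names $\mu,k$ for the images of these measures on $\Gamma_0$.

The Galois group acts on $\HH$. It acts trivially on $U$ by Lemma \ref{good}, so
\begin{equation}\label{ug}
u\,\mu(v)\le g_v ,
\end{equation}
and eigenvectors for non-trivial characters lie in $W$. We index these characters
by \emph{exponents} $j\in(0,1)$, as in the eigensheaf decomposition. Let
$A\subset\Gamma_0$, and suppose that $jd_e\notin\Z$ for every link $e$ leaving $A$.
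Then $\rho_A(j)$ is the Euler characteristic of the $j$-part of the dualizing sheaf
of the curve lying over $A$. Hence, for such $A$ and $j$,
\begin{equation}\label{eigen}
\rho_A(j)>0\ \Longrightarrow\
\text{$W$ has an eigenvector of exponent $j$ supported over $A$.}
\end{equation}

\subsection*{A Clifford-type inequality}

\begin{lem}\label{plt}
{\rm(i)} Each connected component of the set of free vertices is a tree of rational
curves, joined to $\Gamma_t$ by at most one edge. Each edge is fed by at most one
component at a time. Its flow is non-decreasing in a fixed direction, and the
components that feed it decrease with $t$.

{\rm(ii)} Let $e$ be an edge at $v$, let $t\le t_v$, and suppose that
$\sigma_e(t)>\sigma_e(0)$. If $j\in\frac1m\Z$ and $t\le j<1$, then
$\sigma_e(t)\le m\{jn_e\}$, with strict inequality if $t<j$.
\end{lem}
\begin{proof}
Put $c=1-t$ and $\alpha_v=m_v(t-\psi_t(v))$. Numerically over $B$, the divisor
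$D_t\equiv K_{\wt S}+\sum(1-\alpha_v)C_v$ is the positive part of
$K_{\wt S}+\sum\min(1,cm_v)C_v$. The minimal model program for this pair contracts
exactly the free curves. Their log discrepancies $\alpha_v$ are positive, so the
resulting pair is plt at their images. These points are therefore quotient
singularities, and at most one branch of coefficient one passes through each of
them (\cite[\S4.1 and Proposition 5.51]{KM}). This proves the first two assertions
of (i).

The flow of $\eta_Y$ points away from $Y$. Beyond a fed edge there are only free
vertices bounded by frozen ones, so it is never fed from the other side later. The
edges of the deleted chains can also only be fed outwards. Finally, suppose that
$Y$ feeds $e$ at time $t$ and $Y'$ feeds it later. Along the path from $Y'$ to $e$
the function $\psi_t$ is non-increasing, and the last vertex that is rising at time
$t$ lies in $Y$. Hence $Y'\subset Y$.

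(ii) Let $x$ be the image of the node $e=vw$ on the contracted surface, and $r$ the
order of its local class group. Write the fibre there as $m\overline C_v+F^*$. Near
$x$ the boundary is $\overline C_v+cF^*$. The integer
$I=r(F^*\cdot\overline C_v)_x$ is positive, because $e$ has been fed, so that a
frozen curve passes through $x$. Adjunction on $\overline C_v$ gives
$1-\alpha_w=1-1/r+cI/r$, that is,
\[
\sigma_e(t)=m\alpha_w=m(1-cI)/r .
\]
Pulling back the fibre gives $n_e=(qm+I)/r$ with $q\in\Z$. Put $c'=1-j\le c$. Then
$0<c'I<1$ and $c'm\in\Z$, so $\{jn_e\}=\{-c'n_e\}\ge(1-c'I)/r$.
\end{proof}

\begin{lem}\label{stop}
{\rm(i)} A link $e$ lies in $\Gamma_t$ for $t\le1-1/d_e$. Also $\rho_v(j)=0$ for
$j>t_v$.

{\rm(ii)} At time $t_v$ each link at $v$ has flow $0$ or at least $1$. If
$t_v<1-1/m$ and $v$ is not a chain vertex, at most one link has flow $0$.

{\rm(iii)} If $t_v>0$, then $\kappa_v(t_v)\ge2g_v$.
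\end{lem}
\begin{proof}
Let $l_0$ be the number of links at $v$ with $\sigma_e(t_v)=0$, and let $\sum'$ run
over the other edges at $v$. For $j\in\frac1m\Z$ with $t_v\le j<1$, Lemma
\ref{plt}(ii) gives
\begin{equation}\label{low}
\kappa_v(t_v)\ge m\Big(2g_v-2+l_0+\sum\nolimits'\{-jn_e\}\Big),
\end{equation}
and shows that $l_0$ counts all links with $jn_e\in\Z$. If $g_v>0$, then $v$ is never
free, so $t_v=1-1/m$. For $j=t_v$ we have $l_0+\sum'\{-jn_e\}\ge1$ unless $v$ has no
edges, in which case $g_v\ge2$. This proves (iii).

Suppose that $\kappa_v(0)>0$ and $t_v<j$. Then $v$ becomes free after $t_v$, so
$\kappa_v(t_v)=0$. Hence the flow on some edge has increased. That edge has
$jn_e\notin\Z$, and \eqref{low} is strict. It follows that $g_v=0$, that $l_0\le1$,
that the positive integer $\sum_e\{-jn_e\}$ equals $1$, and that no link at $v$ has
$jn_e\in\Z$. In particular $\rho_v(j)=0$.

A vertex with $\kappa_v(0)=0$ is either a chain vertex, and then $\rho_v=0$, or it
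has two tails with $d_e=m/2$ and one link with $d_e=m$. So every link is joined
through chain vertices, along which $d_e$ is constant, to a vertex with
$\kappa_v(0)>0$. By the previous paragraph this vertex rises at least until
$1-1/d_e$. By Lemma \ref{plt}(ii) so do the whole chain and its other end. This
proves (i) and the second part of (ii).

If $t_v=1-1/m$ or $l_0=0$, the positive flows out of $v$ do not change after $t_v$,
so they are integers. At a chain vertex both flows vanish at time $t_v$, by
\eqref{kappa}. In the remaining case $l_0=1$ and $\kappa_v(t_v)=0$. Then a positive
$\sigma_e$ equals $\sum'_{e'\ne e}(m-\sigma_{e'})$, and each term of this sum is at
least $1$.
\end{proof}

The next result plays the role that Clifford's theorem has in Xiao's method. We
write $\partial A$ for the set of links leaving $A$.

\begin{prop}\label{cliff}
Let $A\subset\Gamma_0$ be a set of vertices such that the flow on every link in
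$\partial A$ is directed out of $A$. Then, for $0<t\le1$,
\[
2\sum_{j<t}\rho_A(j)\ \ge\ \sum_{e\in\partial A}(\sigma_e(t)-1)^+
+\sum_{\text{\rm tails at }A}(\sigma_e(t)-d_e).
\]
\end{prop}
\begin{proof}
For a vertex $v$ with $l$ links put
\[
R(t)=2\sum_{j<t}\rho_v(j),\qquad
Q(t)=\sum_{\rm links}(\sigma_e(t)-1)^++\sum_{\rm tails}(\sigma_e(t)-d_e).
\]
It suffices to prove that
\begin{equation}\label{vertex}
R(t)\ge Q(t)-\sum_{\rm links}(-\sigma_e(t)-1)^+,
\end{equation}
because the links inside $A$ cancel when we sum over $v$. Directly from the
definitions,
\begin{align}
R(1)&=(m-1)(2g_v-2+l)+\sum_{\rm tails}(m-d_e)=\kappa_v(0)-(2g_v-2+l)\label{tot0}\\
&=\kappa_v(t)+2-2g_v+\sum_{\rm links}(\sigma_e(t)-1)
+\sum_{\rm tails}(\sigma_e(t)-d_e).\label{tot}
\end{align}
For $t\le t_v$ all flows lie in $[0,m]$. So \eqref{kappa} shows that
$\kappa_v(t)\ge2g_v-2+\sum_{\rm links}(1-\sigma_e)^+$, which means that
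$R(1)\ge Q(t)$.

Let $t>t_v$, so that $R(t)=R(1)$. If $t_v=1-1/m$, then $Q(t)=Q(t_v)$ and we are done.
At a chain vertex, \eqref{vertex} follows from $\kappa_v\ge0$. Otherwise $g_v=0$, and
by Lemma \ref{stop}(ii) all links but at most one have $\sigma_e\ge1$. The remaining
link can only be fed towards $v$, and \eqref{vertex} follows from \eqref{tot}.

Let $t\le t_v$. If $\rho_v(j)\le0$ for all $j\ge t$, then $R(t)\ge R(1)\ge Q(t)$.
Otherwise let $j\ge t$ be minimal with $\rho_v(j)>0$. Then $j\le t_v$,
$R(t)\ge R(j)$ and $Q(t)\le Q(j)$, so we may assume that $t=j$.

Let $A_e$ be the set of $x\in(0,1)\cap\frac1m\Z$ with $m\{xn_e\}<\sigma_e(j)$, where
for a tail we exclude the $x$ with $xn_e\in\Z$. By Lemma \ref{plt}(ii),
$A_e\subset(0,j)$. Counting residues gives $|A_e|\ge\sigma_e-1$ for a link and
$|A_e|\ge\sigma_e-d_e$ for a tail. So $\sum|A_e|\ge Q(j)$.

Put $\beta^*_e=1$ if $e$ is a link with $jn_e\in\Z$, and $\beta_e^*=\beta_e(j)$
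otherwise. For positive $x,x'\in\frac1m\Z$ with $x+x'=j$, we claim that
\[
\beta_e(x)+\beta_e(x')\ge\beta_e^*+\tfrac12\big(1_{A_e}(x)+1_{A_e}(x')\big).
\]
If $jn_e\in\Z$, then $A_e$ is empty and the claim is clear. If not, then
$\sigma_e(j)\le m\{jn_e\}$. When $xn_e\in\Z$ we get $x'\notin A_e$ and
$\beta_e(x')=\beta_e^*$, so the claim holds, and likewise when $x'n_e\in\Z$. In the
remaining case $\beta_e(x)+\beta_e(x')-\beta_e^*$ is $0$ or $1$, and it is $1$ as soon
as $\{xn_e\}$ or $\{x'n_e\}$ is smaller than $\{jn_e\}$. This proves the claim.

The integer $2g_v-2+\sum\beta_e^*$ is at least $g_v-1+\rho_v(j)>-1$, so it is
non-negative. Summing the claim over $e$ and $x$ therefore gives
$R(j)\ge\sum|A_e|\ge Q(j)$.
\end{proof}

\subsection*{The local inequality}

Put $\psi=\psi_1-\psi_0\ge0$, and orient the edges along their flows. Let
$\Gamma'_+$ be the set of edges of $\Gamma'$ lying over links with $\sigma_e(1)>0$.

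\begin{prop}\label{local}
We have
\[
\chi_F+(u-1)\int\psi\,d\mu-\frac{\EE_F}4\ \le\ \sum_{e'\in\Gamma'_+}L_{e'}b_{e'} .
\]
\end{prop}
\begin{proof}
We ignore finitely many values of $t$. By \eqref{ug}, free vertices carry no mass
of $\mu$. Together with Lemma \ref{stop}(i), this shows that the left hand side is
$\int_0^1\sum_Y\delta_Y\,dt$, where $Y$ runs over the components of $\Gamma_t$ and
\[
\delta_Y=\sum_{j>t}\rho_Y(j)+(u-1)\mu(Y)-\tfrac12\kappa_Y(t).
\]
Sum \eqref{tot} over the connected graph $Y$ and use \eqref{ug}. This gives
\begin{equation}\label{d1}
\delta_Y\le1-\mu(Y)-\sum_{j<t}\rho_Y(j)+\tfrac12\sum_{\partial Y}(\sigma_e-1)
+\tfrac12\sum_{\text{tails at }Y}(\sigma_e-d_e).
\end{equation}

\smallskip\noindent\emph{Step 1: assigning eigenvectors to components.}
Consider the pairs $(j,Z)$ where $Z$ is a component of $\Gamma_j$ and $\rho_Z(j)>0$.
By Lemma \ref{stop}(i) and \eqref{eigen}, for each pair we can choose a unit
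eigenvector $\zeta$ of exponent $j$ supported over $Z$. These vectors form an
orthonormal system in $W$. Order them totally, by increasing exponent. Let
$\nu_\zeta$ be the probability measure on $Z$ defined by
$\int\phi\,d\nu_\zeta=\langle\phi\zeta,\zeta\rangle$.

To a component $Y$ of $\Gamma_t$ we assign the first $\zeta$ with $j>t$ and
$Z\subset Y$, if there is one. The times at which a given $\zeta$ is assigned form an
interval ending at $j$. Let $\Psi_\zeta^t$ be the integral of the corresponding
functions $\eta_Y$ over the part of this interval after $t$. Put $\Psi=\Psi_\zeta^t$
if $\zeta$ is assigned to $Y$, and $\Psi=0$ if no vector is. For an edge leaving $Y$
or fed by $Y$, put $\bar\sigma_e=\sigma_e(t)+\nabla_e\Psi$.

If no vector is assigned to $Y$, then $\rho_Y(j)\le0$ for all $j>t$. By \eqref{ug} and
Lemma \ref{stop}(ii), (iii),
\begin{equation}\label{d2}
\delta_Y\le\sum_{v\in Y}\big(g_v-\tfrac12\kappa_v(t)\big)
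\le-\tfrac12\sum_{\partial Y}(1-\bar\sigma_e)^+ .
\end{equation}

Suppose that $\zeta$, of exponent $j$, is assigned to $Y$. Then $\rho_Y\le0$ on
$(t,j)$ and $\bar\sigma_e\le\sigma_e(j)$. Apply Proposition \ref{cliff} to $Y$ at time
$j$ and substitute in \eqref{d1}. We get
\[
\delta_Y\le1-\mu(Y)-\tfrac12\sum\nabla_e\Psi-\tfrac12\sum_{\partial Y}(1-\bar\sigma_e)^+,
\]
where the first sum is over all edges leaving $Y$. A vertex that is free at time $t$
is free or frozen later, so $\Psi$ has non-positive net outflow there. Hence
$\langle\eta_Y,\Psi\rangle\le\sum\nabla_e\Psi$, and
\begin{equation}\label{d3}
\delta_Y\le\int\eta_Y\,d(\nu_\zeta-\mu)-\tfrac12\langle\eta_Y,\Psi_\zeta^t\rangle
-\tfrac12\sum_{\partial Y}(1-\bar\sigma_e)^+ .
\end{equation}

\smallskip\noindent\emph{Step 2: integration.}
For fixed $\zeta$, the first two terms of \eqref{d3} integrate to
\[
\int\Psi_\zeta^0\,d(\nu_\zeta-\mu)-\tfrac14\langle\Psi_\zeta^0,\Psi_\zeta^0\rangle .
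\]

To treat the last term, suppose that $Y$ feeds a link $e$ with $\sigma_e(t)<1$,
through $e_0\in\partial Y$. By Lemma \ref{stop}(ii), only chain vertices lie between
$e_0$ and $e$. They cannot freeze before the flow reaches $1$, because final flows
are integers. So $e$ and $e_0$ have the same flow until then. By Lemma \ref{plt}(i),
once $\zeta$ has been replaced as the vector assigned to the component feeding an
edge, it does not return. Therefore $(1-\bar\sigma_e)^+=(1-\bar\sigma_{e_0})^+$.
Moreover $\sum L_e\,\partial_t\sigma_e\le1$ along this chain, since $0\le\eta_Y\le1$.

Edges outside $\Gamma_0$ carry no current of $\nu_\zeta-\mu$, so they contribute
non-positive terms. Thus \eqref{d2} and \eqref{d3} give
\[
\int_0^1\sum_Y\delta_Y\,dt\le\sum_eL_e\Theta_e,\qquad
\Theta_e=\sum_{\zeta\in\mathcal S}\Big(i_\zeta x_\zeta-\frac{x_\zeta^2}4\Big)
-\frac12\int(1-\bar\sigma_e)^+d\sigma_e .
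\]
Here $e$ runs over the links with $\sigma_e(1)>0$, $i_\zeta=i_e(\nu_\zeta-\mu)$,
$x_\zeta=\nabla_e\Psi^0_\zeta$, and $\mathcal S$ is the set of $\zeta$ with $x_\zeta>0$.

\smallskip\noindent\emph{Step 3: the estimate on each edge.}
Let $d=d_e$ and let $e'$ lie over $e$. It remains to prove that
$\Theta_e\le d^2b_{e'}$. We have $\Theta_e\le\sum_{\mathcal S}i_\zeta^2$, and
$\langle\phi_{e'}\zeta,\zeta\rangle=i_\zeta/d$ by symmetry. Each $\zeta\in\mathcal S$ is
supported over a component that feeds $e$, so its $e'$-coordinate vanishes. If $e'$
is not a bridge, we conclude by Lemma \ref{edge}(i).

\smallskip

\emph{Let $e'$ be a bridge and $d\ge2$.} One side $A$ of $e'$ has $d$ disjoint
translates. Put $x=\mu(A)\le1/d$. Up to sign, $\phi_{e'}=1_A-x$ and
$\phi_{e'}(e')=\frac12-x$. The vectors of $\mathcal S$ are either all supported outside
the translates of $A$, or all supported on them.

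Consider the first case, including $\mathcal S=\emptyset$. Take a non-zero vector of
$\HH$ supported on $A$, subtract a disjoint translate, and normalize. We get a unit
vector of $W$, orthogonal to $\mathcal S$, with diagonal entry $\frac12-x$. Hence
$b_{e'}\ge\sum_{\mathcal S}(i_\zeta/d)^2$.

In the second case, the exponents of the vectors in $\mathcal S$ exceed $1-1/d$, by
Lemma \ref{stop}(i). So their characters are non-trivial on the stabilizer of $A$,
and distinct exponents give distinct characters of it. The restrictions of these
vectors to $A$ are therefore orthogonal and lie in $W$. Hence
\[
b_{e'}\ge|\mathcal S|(1-x)^2-(\tfrac12-x)^2\ge|\mathcal S|(\tfrac1d-x)^2
=\sum_{\mathcal S}(i_\zeta/d)^2 .
\]

\emph{Let $e'$ be a bridge and $d=1$.} Let $A\subset\Gamma_0$ be the side from which
$e$ is fed. All the $i_\zeta$ with $\zeta\in\mathcal S$ equal $i=1-\mu(A)$, and
\[
b_{e'}\ge n\,i^2-(i-\tfrac12)^2,
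\]
where $n\ge|\mathcal S|$ is the dimension of the space of vectors in $W$ supported
over $A$.

Suppose that $i\le\frac12$. Integrate the inequality
\[
\big(\tfrac12(1-\sigma_e)-i\big)^+\le\tfrac12(1-\bar\sigma_e)^+
+\big(\tfrac12(\bar\sigma_e-\sigma_e)-i\big)^+
\]
against $d\sigma_e$. We have $\sigma_e(1)\ge1$, and for each $\zeta\in\mathcal S$ the
difference $\bar\sigma_e-\sigma_e$ runs from $x_\zeta$ down to $0$. So
\[
(\tfrac12-i)^2\le\tfrac12\int(1-\bar\sigma_e)^+d\sigma_e
+\sum_{\mathcal S}(\tfrac12x_\zeta-i)^2=|\mathcal S|\,i^2-\Theta_e ,
\]
as required.

Suppose that $i\ge\frac12$. It suffices to show that $n>|\mathcal S|$, or that some
$\zeta\in\mathcal S$ has $x_\zeta\le1$, since then
$ix_\zeta-x_\zeta^2/4\le i^2-(i-\frac12)^2$. By \eqref{tot0}, $\sum_j\rho_v(j)\ge0$ for
every $v$, and the inequality is strict if $m_v\ge2$ and $\kappa_v(0)>0$. A rising
vertex from which $e$ is fed has these properties. So there is a least $j$ with
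$\rho_A(j)>0$, and Proposition \ref{cliff} gives $\sigma_e(j)\le1$. If some
$\zeta\in\mathcal S$ has exponent $j$, then $x_\zeta\le1$. If none does, then
$n>|\mathcal S|$ by \eqref{eigen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\kappa_v(0)=(2g-2)k(v)$, we have
$\EE_F=D_1^2-D_0^2=4(g-1)\int\psi\,dk-\langle\psi,\psi\rangle$. Write
$k=\mu+(k-\mu)$ and complete the square on each edge where $\nabla_e\psi\ne0$. This
gives
\[
\frac{\EE_F}{4(g-1)}\le\int\psi\,d\mu+(g-1)\sum_{\Gamma'_+}L_{e'}\iota_{e'}^2 .
\]
Using $1\le u^*\le u$, Proposition \ref{local} and Lemma \ref{edge}(ii), we obtain
\begin{align*}
\chi_F-\frac{g-u^*}{4(g-1)}\EE_F
&=\chi_F-\frac{\EE_F}4+(u^*-1)\frac{\EE_F}{4(g-1)}\\
&\le\sum_{\Gamma'_+}L_{e'}\big(b_{e'}+(g-1)(u^*-1)\iota_{e'}^2\big)
\le\sum_{\Gamma'}L_{e'}\lambda_{e'} .
\end{align*}
Sum over the singular fibres, and compare with Proposition \ref{semistable} for $f'$,
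divided by $N$. By \eqref{bc} we get $(g-u^*)K_f^2\ge4(g-1)\chi_f$.
\end{proof}

\section{Examples}

\begin{ex}
The double covers of products in \cite[Example 4.1]{BS} show that Theorem \ref{main}
is sharp for $1\le u\le g/2$. Let $C$ be an elliptic or hyperelliptic curve of genus
$u$, and let $P$ be a ramification point of a double cover $C\to\mathbb P^1$. Take
the double cover of $C\times\mathbb P^1$ branched along a smooth member of $|2L|$,
where $L=\mathcal O_C((g+1-2u)P)\boxtimes\mathcal O(1)$. Its projection to
$\mathbb P^1$ has genus $g$, and $q_f=u_f=u$, $K_f^2=4(g-1)$, $\chi_f=g-u$.
\end{ex}

\begin{ex}
The following fibrations are of the kind found by Lu and Zuo \cite{LZ2}. Let $Q$ be a
general polynomial of degree $2n$, and consider the curves of genus $g=2n+1$
\[
y^2=x(x-1)(x-2),\qquad z^2=x\,Q(t^2x),\qquad t\in\mathbb P^1 .
\]
They are bidouble covers of the line. Two of the three quotients are constant, of
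genera $1$ and $n$, and they give a good factor of rank $u=(g+1)/2$.

The third quotient is $w^2=(x-1)(x-2)Q(t^2x)$. Its branch curve has bidegree
$(2n+2,4n)$ and, besides nodes, two pairs of infinitely near points of multiplicity
$2n$. Hence $\chi_f=2n^2-2n(n-1)=2n$. The fibration is semistable. It has $8n$ fibres
with one node, and the fibres over $0$ and $\infty$ have two nodes each. So
$e_f=8n+4$ and
\[
s(f)=8-\frac4{g-1}.
\]
For $g=3$ this is the bound $6$ of Theorem \ref{main}. For every odd $g$ it exceeds
the bound by less than $4/(g-1)$.
\end{ex}

\begin{ex}
The bound is also attained for $(g,u)=(4,3)$, by a good factor that is not unitary.
Consider the six-dimensional space of admissible double covers of curves of genus one
with six branch points. The Prym map is generically finite \cite{MN}, and it extends
to a morphism to the Satake compactification of the corresponding moduli space of
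abelian threefolds.

One boundary divisor parametrizes covers of an irreducible nodal curve which are
ramified at the node. On all the others the Prym variety is non-compact or
non-simple, so their images have codimension at least two. Pull back a general
complete intersection curve and make a finite base change. We obtain a non-isotrivial
stable family of genus $4$ whose Prym varieties form an abelian scheme of relative
dimension $3$.

Let $n$ be the degree of the Hodge bundle of the quotient family of genus one, and $K$
its relative canonical class. This family has $12n$ nodes, counted with multiplicity,
and the branch divisor $R$ satisfies $KR=-R^2=6n$. Hence $K_f^2=2(K+R/2)^2=9n$ and
$e_f=6n$. So $s(f)=36/5$, which is the bound of Theorem \ref{main} for $u^*=7/3$.
\end{ex}

\begin{rem}
The condition on local monodromy cannot be dropped. For a general polynomial $P$ of
degree $g+1$ in the first variable and of even positive degree in $t$, the fibration
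$y^2=P(x^2,t)$ has slope $4(g-1)/g$. Its Jacobian nevertheless has a factor of
dimension $[g/2]$.
\end{rem}

\end{document}
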